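\documentclass[12pt,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{npar}[theorem]{}
\numberwithin{equation}{theorem}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\gl}{\mathfrak{gl}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Gelfand--Fuks cohomology of the\\ noncommutative formal disk}
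\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Fix a field $\kk$ of characteristic $0$, and let $\cD_n$ be the Lie algebra of continuous derivations of the algebra $\kk\langle\!\langle x_1,\dots,x_n\rangle\!\rangle$ of noncommutative power series. Its elements are the vector fields on the noncommutative formal disk. In noncommutative formal geometry (\cite{Ko}, \cite{Ka}, \cite{Or}) it takes the place of the Lie algebra $W_n$ of ordinary formal vector fields. The problem addressed here is to compute the continuous cohomology $H^\bullet(\cD_n,\kk)$.

The cohomology of $W_n$ was found by Gelfand and Fuks in 1970 (\cite{GF}). To our knowledge, the cohomology of $\cD_n$ has been determined only for $n=1$, where $\cD_1=W_1$. The closest earlier results are stable ones. Markl, Merkulov and Shadrin \cite{MMS} computed the cohomology of the wheeled completion of the $A_\infty$ operad. Dotsenko \cite{Do}, extending a theorem of Fuchs \cite{Fu83}, computed the stable homology of the derivations without constant term of a free algebra over an operad. Such results apply when $n$ is large compared with the tensor degree. They do not determine $H^\bullet(\cD_n,\kk)$, because its positive degree part turns out to be entirely unstable.

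We compute this cohomology for every $n$. Introduce variables indexed by $a,k\ge1$, each with a degree and a weight:
\[
\begin{array}{c|cccc}
 & h_k & c_k & b_{a,k} & e_{a,k}\\ \hline
\text{degree} & 2k-1 & 2k & 2(a+k) & 2(a+k)+1\\
\text{weight} & 0 & k & a+k & a+k+1
\end{array}
\]
Put $dh_k=c_k$ and $db_{a,k}=e_{a,k}$. Let $\Theta$ be the free graded commutative algebra on the $b_{a,k}$ and $e_{a,k}$, with augmentation ideal $\Theta_+$. Define
\[
R_n=\bigl(\kk[c_1,c_2,\dots]\otimes\Theta\bigr)\big/(\text{weight}>n),\qquad
P_n=\bigl(\kk[c_1,c_2,\dots]\otimes\Theta_+/d\Theta\bigr)_{\text{weight}=n}.
\]

\begin{atheorem}\label{thmA}
For every $n\ge1$ there is an explicit quasi-isomorphism of differential graded algebras $\Lambda(h_1,\dots,h_n)\otimes R_n\to C^\bullet(\cD_n,\kk)$. Consequently
\[
H^\bullet(\cD_n,\kk)\ \simeq\ H^\bullet(W_n,\kk)\ \oplus\ \bigl(H^\bullet(\gl_n,\kk)\otimes P_n\bigr).
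\]
The first summand is embedded by the abelianization map $\cD_n\to W_n$. All products of classes of positive degree vanish.
\end{atheorem}

The Poincar\'e polynomials $P_n(t)$ of the spaces $P_n$ are given by
\[
\sum_{n\ge1}P_n(t)z^n=\frac1{1+zt}\ \prod_{k\ge1}\frac1{1-z^kt^{2k}}\ 
\Biggl(\,\prod_{p\ge2}\Bigl(\frac{1+z^{p+1}t^{2p+1}}{1-z^pt^{2p}}\Bigr)^{p-1}-1\Biggr).
\]
For $n=1,\dots,6$ they are $0$, $t^4$, $3t^6$, $8t^8$, $17t^{10}$ and $2t^{11}+37t^{12}$. So there are classes with no commutative counterpart for every $n\ge2$. They also occur in lower degrees than the classical ones: the first one lies in degree $2n-(\frac12+o(1))(3n)^{2/3}$, whereas $H^j(W_n,\kk)=0$ for $0<j\le2n$. Theorem \ref{thmA} gives the homology of the Lie algebra $\Der\kk\langle x_1,\dots,x_n\rangle$ of polynomial derivations as well (Corollary \ref{cor}).

\begin{npar}
For $W_n$, the only relation among invariant tensors that affects the answer is the vanishing of a product of $n+1$ odd variables. For $\cD_n$ there are others, because the Taylor coefficients of a vector field are no longer symmetric. We control all of them by means of a single complex $\cG$ that does not depend on $n$. It is made of planar trees and wheels, and it is graded by weight.

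\begin{atheorem}\label{thmB}
For every $n\ge1$ the relative cochain complex $C^\bullet(\cD_n,\gl_n;\kk)$ has a finite filtration whose associated graded complex is the weight $n$ component of $\Sym(\cG)$.
\end{atheorem}
\end{npar}

\begin{npar}\textbf{Outline of the paper.}
Section \ref{sec1} fixes notation, writes down the cochains appearing in Theorem \ref{thmA}, and lists the known results that we use. In section \ref{sec2} we construct $\cG$ and compute its cohomology.

Section \ref{sec3} proves Theorem \ref{thmB}. After a Fourier transform in the odd variables, the relative complex becomes the cokernel of one operator on graphs. The leading term of this operator, with respect to the number of connected components, is the divergence, and the divergence is injective. In section \ref{sec4} we combine these results to prove Theorem \ref{thmA}.
\end{npar}

\section{Notations and recollections}\label{sec1}

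Repeated tensor indices are summed. Derivatives in odd variables are left derivatives, and $\Sym$ denotes the free graded commutative algebra.

\begin{npar}\textbf{Cochains of $\cD_n$.}
For a possibly empty word $J$ in the letters $1,\dots,n$, let $m^i_J$ be the functional that sends a derivation $\xi$ to minus the coefficient of the monomial $x_J$ in $\xi(x_i)$. The complex $C^\bullet(\cD_n,\kk)$ of continuous cochains is the exterior algebra on the $m^i_J$, with
\[
dm^i_J=\sum_{J=J'KJ''}m^l_K\,m^i_{J'lJ''}.
\]
We write $\theta^i=m^i_\emptyset$ and $\omega^i_j=m^i_j$. From now on the notation $m^i_J$ is reserved for words of length $|J|\ge2$.

Let $B_n$ be the subalgebra generated by the $\theta^i$ and the $m^i_J$. The \emph{weight} of a monomial is the number of its factors $\theta$. The relative complex is
\[
C_n=C^\bullet(\cD_n,\gl_n;\kk)=B_n^{GL_n}.
\]
Its differential is obtained by discarding the terms that contain $\omega$. Thus $d=d_0+d_1$ with $d_1=\theta^l\iota_l$, where $d_0$ and $\iota_l$ are the derivations of $B_n$ that kill $\theta$ and satisfy
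\[
d_0m^i_J=\sum_{\substack{J=J'KJ''\\ 2\le|K|<|J|}}m^l_K\,m^i_{J'lJ''},\qquad\qquad
\iota_lm^i_J=\sum_{J=J'J''}m^i_{J'lJ''}.
\]
We have $d_0^2=0$ on $B_n$, and $d_0d_1+d_1d_0=0$ on the invariants $C_n$.
\end{npar}

\begin{npar}\textbf{Basic cochains.}\label{basic}
Consider the following matrices with entries in $B_n$:
\[
X^i_j=-\theta^rm^i_{rj},\qquad Y^i_j=\theta^rm^i_{jr},\qquad Z^i_j=\theta^r\theta^sm^i_{rjs}.
\]
Since the $\theta^r$ anticommute, the formulas above give
\begin{equation}\label{XYZ}
d_0X=d_0Y=0,\qquad d_1X=d_1Y=Z,\qquad d_0Z=YX-XY.
\end{equation}
The curvature $\Omega=d\omega+\omega^2$ equals $Y-X$. Put
\[
c_k=\tr\Omega^k,\qquad b_{a,k}=\tr(X^a\Omega^k),\qquad
e_{a,k}=db_{a,k}=\sum_{j=0}^{a-1}\tr(X^jZX^{a-1-j}\Omega^k).
\]
These elements of $C_n$ have the degrees and weights listed in the introduction, and $dc_k=0$. Every element of $B_n$ of weight greater than $n$ is zero. We therefore obtain a homomorphism of differential graded algebras
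\[
\varphi\colon R_n\to C_n.
\]
Let $h_k\in C^{2k-1}(\cD_n,\kk)$ be the Chern--Simons form of $\omega$ with $dh_k=c_k$. The restrictions of $h_1,\dots,h_n$ to $\gl_n$ freely generate $H^\bullet(\gl_n,\kk)$. With them, $\varphi$ extends to
\[
\widehat\varphi\colon\Lambda(h_1,\dots,h_n)\otimes R_n\to C^\bullet(\cD_n,\kk).
\]
\end{npar}

\begin{npar}\textbf{Graphs.}\label{graphs}
By Schur--Weyl duality, the map $\kk[S_r]\to\End_{GL(V)}(V^{\otimes r})$ is surjective. Its kernel is the sum of the matrix blocks belonging to Young diagrams with more than $\dim V$ rows.

Hence the invariants in $B_N$ are spanned by complete contractions of indices, which we draw as graphs. A factor $m^i_J$ is a vertex with one output and $|J|$ ordered inputs, and a factor $\theta$ is a leaf. A graph determines its contraction up to sign. Suppose that $N$ is large compared with the number of edges. Then a graph is zero exactly when one of its automorphisms permutes the odd factors by an odd permutation, and nonzero, pairwise non-isomorphic graphs are linearly independent. The same holds for tensors with free indices.

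Graphs will always be evaluated in such an auxiliary dimension $N\gg n$. Thus all operators on graphs are explicit differential operators, which fixes their signs. We use three spaces of connected graphs.
\begin{itemize}
\item $\cT_p$, for $p\ge2$, is spanned by the planar rooted trees with $p$ leaves. A tree $T$ gives a vector $(T^i)$.
\item $E_p$, for $p\ge1$, is spanned by the trees with $p$ leaves and one further, unfilled input. Such a tree gives a matrix; $X$, $Y$ and $Z$ are examples.
\item $\cW_p$, for $p\ge1$, is spanned by the \emph{wheels} with $p$ leaves, that is, the connected graphs with no free index. A wheel has exactly one oriented cycle.
\end{itemize}
All three are complexes under $d_0$. Omitting the subscript means taking the direct sum over $p$.
\end{npar}

We will use the following known results. Put $U=\Lambda(h_1,\dots,h_n)\otimes\kk[c_1,\dots,c_n]$, and let $U^{(j)}$ be the quotient of $U$ by the elements of weight greater than $j$.

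\begin{theorem}\label{known}\leavevmode
\begin{enumerate}[label=\alph*)]
\item \textup{(Gelfand--Fuks, Vey; \cite{GF}, \cite{Fu86})} The Chern and Chern--Simons forms give a quasi-isomorphism $U^{(n)}\to C^\bullet(W_n,\kk)$. The cohomology of positive degree has a basis of monomial cocycles of weight greater than $n/2$, and it vanishes in degrees at most $2n$.
\item \textup{(\cite{St}, \cite{LV})} The complex $(\cT_p,d_0)$, which is the cellular chain complex of an associahedron, has one-dimensional cohomology. It is spanned by the class of any binary tree.
\item \textup{(Feigin--Tsygan \cite{FT}; see also \cite{BKR})} Let $F\to A$ be a resolution of an algebra by a non-negatively graded chain algebra that is free as a graded algebra. Then the homology of $F/(\kk+[F,F])$ is the reduced cyclic homology $\overline{HC}_\bullet(A)$. A morphism between two such resolutions induces an isomorphism on this homology.
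\item \textup{(\cite{Lo})} In polynomial degree $p\ge1$, the space $\overline{HC}_j(\kk[x,y])$ has dimension $p+1$ for $j=0$, dimension $p-1$ for $j=1$, and dimension $0$ for $j\ge2$.
\end{enumerate}
\end{theorem}

\section{Trees and wheels}\label{sec2}

\begin{npar}
There are two natural ways to close a tree into a wheel. Its output can be joined to one of its leaves, or to a new input of one of its vertices:
\[
\Div T=\frac{\partial T^l}{\partial\theta^l}\in\cW_{p-1},\qquad \kappa T=\iota_lT^l\in\cW_p\qquad(T\in\cT_p).
\]
The operator $\partial/\partial\theta^l$ anticommutes with $d_0$, and its anticommutator with $d_1$ is $\iota_l$. Therefore
\begin{equation}\label{cartan}
\Div d_0=-d_0\Div,\qquad \kappa=\Div d_1+d_1\Div.
\end{equation}
\end{npar}

The first lemma is a planar, signed analogue of the injectivity of the divergence on rooted trees, which is known from the theory of Butcher series (\cite{CM}, \cite{IQT}; see \cite[Proposition 5.1]{DL}).

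\begin{lemma}\label{inj}
The map $\Div\colon\cT_{p+1}\to\cW_p$ is injective.
\end{lemma}

\begin{proof}
For a tree $T$, let $\beta(T)$ be the largest number of leaves in a branch attached to its root vertex. A single leaf counts as a branch.

Take a nonzero linear combination of trees, and choose a tree $T$ occurring in it with $\beta(T)$ maximal. Let $v$ be the root vertex of $T$, and let $S$ be a branch at $v$ with $\beta(T)$ leaves. Since $v$ has at least two inputs, there is a leaf outside $S$. Joining the output of $v$ to this leaf gives a wheel $G$. The cycle of $G$ passes through $v$ and does not enter $S$.

Every way of obtaining $G$ from a tree and a leaf is undone by cutting the output edge of some vertex $v'$ of the cycle. If $v'\ne v$, the resulting tree $T'$ has root vertex $v'$. The branch of $T'$ that contains $v$ contains $S$ and at least one more leaf, so $\beta(T')>\beta(T)$. Hence $T'$ does not occur in our combination, and it is not isomorphic to $T$.

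In particular, every automorphism of $G$ fixes $v$. It is then trivial, because inputs are ordered, and so $G\ne0$. Moreover, the coefficient of $G$ in the divergence of our combination is, up to sign, the coefficient of $T$. This is nonzero.
\end{proof}

\begin{npar}
The \emph{defect} of a graph in $E$ or $\cW$ is its number of leaves minus its number of vertices. It is non-negative, it has the same parity as the degree, and $d_0$ lowers it by one. We write $H_j(\cW_p)$ for the $d_0$-homology in defect $j$.

Let $T_p\in\cT_p$ be the binary tree $Y^{p-1}\theta$. Let $\kk[x,y]_p$ denote the space of homogeneous polynomials of degree $p$, taken to be zero for $p<0$, and put
\[
s_p=x^p+x^{p-1}y+\dots+y^p.
\]
The cohomology of the complex of wheels with labelled leaves was determined in \cite{MMS}. We need only the case of odd leaves, but together with the maps $d_1$ and $\Div$, so we give a direct argument.
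\end{npar}

\begin{lemma}\label{wheels}\leavevmode
\begin{enumerate}[label=\alph*)]
\item $H_j(\cW_p)=0$ for $j\ge2$, and there are isomorphisms
\[
H_0(\cW_p)\simeq\kk[x,y]_p,\qquad H_1(\cW_p)\simeq\kk[x,y]_{p-2}.
\]
For a noncommutative polynomial $w$, the first sends $\tr w(X,Y)$ to $w(x,y)$. The second sends a cycle of the form $\tr(w(X,Y)Z)$ to $w(x,y)$.
\item The map $H_0(\cW_p)\to H_1(\cW_{p+1})$ induced by $d_1$ is $\partial_x+\partial_y$.
\item The class of $\Div T_{p+1}$ in $H_0(\cW_p)$ is $s_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Under matrix multiplication, $E$ is the free non-unital graded algebra on the trees whose unfilled input belongs to the root vertex. The trace identifies $E/[E,E]$ with $\cW$, since both are spanned by cyclic words in these generators, with the same sign rule.

Sorting trees by the position of the unfilled input splits the complex $E_p$ into $p+1$ copies of $\cT_{p+1}$. By Theorem \ref{known}(b), the homology of $E_p$ has the basis $X^aY^{p-a}$, $0\le a\le p$. Together with \eqref{XYZ}, this shows that $\kk\oplus E$ is a free resolution of $\kk[x,y]$.

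The subalgebra $F=\kk\langle X,Y,Z\rangle$, with $d_0Z=YX-XY$, is the standard free resolution of $\kk[x,y]$. By Theorem \ref{known}(c), the inclusion $F/(\kk+[F,F])\to\cW$ is a quasi-isomorphism, and Theorem \ref{known}(d) gives the dimensions of the homology. The description of $H_0$ follows.

On the defect one part of $F/[F,F]$, consider the map $\tr(w(X,Y)Z)\mapsto w(x,y)$. It kills boundaries, because in a boundary $w$ lies in the ideal generated by $YX-XY$. The elements $\tr((\alpha X+\gamma Y)^{p-2}Z)$ with $\alpha,\gamma\in\kk$ are cycles, and their images span $\kk[x,y]_{p-2}$. The induced map on $H_1(\cW_p)$ is thus surjective, and it is bijective by a dimension count. This proves (a).

Part (b) follows from (a) and the identities $d_1X=d_1Y=Z$.

For (c), put $X(v)^i_j=-v^rm^i_{rj}$ for an odd vector $v$, so that $X(\theta)=X$. Let $M_p$ be the matrix with entries $\partial T_p^i/\partial\theta^j$. Then $\Div T_p=\tr M_p$ and $M_2=X+Y$. Differentiating $T^i_{p+1}=T_p^r\theta^sm^i_{rs}$ gives
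\[
M_{p+1}=YM_p+X(T_p).
\]
We also have
\[
d_0\bigl(T_p^r\theta^sm^i_{rsj}\bigr)=\bigl(X(T_p)X-X(T_{p+1})\bigr)^i_j,
\]
and this remains true for $p=1$ with $T_1=\theta$. By induction, the class of $X(T_p)$ in the homology of $E$ is $x^p$. Hence the class of $M_{p+1}$ is $ys_{p-1}+x^p=s_p$.
\end{proof}

\begin{npar}\textbf{The complex $\cG$.}\label{defG}
Adjoin to $B_N$ odd variables $\pi_l$ of degree $-1$ and weight $0$, transforming dually to the $\theta^l$. Put $u=\pi_l\theta^l$, and put $\pi T=\pi_lT^l$ for a tree $T$. Let $\overline\cW_p=\cW_p/\Div\cT_{p+1}$. We define $\cG=\bigoplus_{p\ge1}\cG_p$, graded by weight, by
\[
\cG_1=\kk u\oplus\overline\cW_1,\qquad \cG_p=\pi\cT_p\oplus\overline\cW_p\quad(p\ge2).
\]
The differential is
\[
d'u=0,\qquad d'(\pi T)=-\pi(d_0T)+\kappa T,\qquad d'G=d_0G\quad(G\in\overline\cW).
\]
By \eqref{cartan}, $d_0$ descends to $\overline\cW$, and $\kappa T=d_1\Div T$ in $\overline\cW$. Both $d_1$ (on $\cW$) and $\Div$ anticommute with $d_0$, so $(d')^2=0$.
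\end{npar}

The formulas of \ref{basic} define elements $c_k$, $b_{a,k}$ and $e_{a,k}$ of $\cW$. They are $d_0$-cycles, so they give cocycles in $\cG$.

\begin{proposition}\label{HG}
The classes of $u$, $c_k$, $b_{a,k}$ and $e_{a,k}$, for $a,k\ge1$, form a basis of $H^\bullet(\cG)$.
\end{proposition}

\begin{proof}
Lemma \ref{inj} gives a short exact sequence of complexes
\[
0\to\cT_{p+1}\to\cW_p\to\overline\cW_p\to0.
\]
By Theorem \ref{known}(b) and Lemma \ref{wheels}(c), the first map is injective on cohomology, with image $\kk s_p$. Hence
\[
H^\bullet(\overline\cW_p)=\bigl(\kk[x,y]_p/\kk s_p\bigr)\oplus\kk[x,y]_{p-2}.
\]

For $p\ge2$, consider next the sequence $0\to\overline\cW_p\to\cG_p\to\pi\cT_p\to0$. Its connecting map sends the class of $\pi T_p$ to the class of $d_1\Div T_p$. By Lemma \ref{wheels}, this is the nonzero element
\[
(\partial_x+\partial_y)s_{p-1}=p\,s_{p-2}
\]
of the second summand. We conclude that
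\[
H^\bullet(\cG_1)=\kk u\oplus\bigl(\kk[x,y]_1/\kk s_1\bigr),\qquad
H^\bullet(\cG_p)=\bigl(\kk[x,y]_p/\kk s_p\bigr)\oplus\bigl(\kk[x,y]_{p-2}/\kk s_{p-2}\bigr).
\]

Since $s_j(x,x)\ne0$, the monomials $x^a(y-x)^k$ with $a\ge0$, $k\ge1$ and $a+k=j$ form a basis of $\kk[x,y]_j/\kk s_j$. In the first summands, $c_k$ and $b_{a,k}$ have the classes $(y-x)^k$ and $x^a(y-x)^k$. In the second summands, $e_{a,k}=d_1b_{a,k}$ has the class $a\,x^{a-1}(y-x)^k$. These are the required bases.
\end{proof}

\section{The relative complex}\label{sec3}

We now fix $n$ and describe $C_n$ by generators and relations.

\begin{npar}\textbf{Fourier transform.}
Let $K^0$ be the space of $GL_N$-invariants of weight $n$ in the algebra generated by $\theta$, $m$ and $\pi$. Decomposing graphs into connected components, we find that
\[
K^0=\Sym(\kk u\oplus\pi\cT\oplus\cW)_n,
\]
where the subscript denotes the weight.

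Take an element of $K^0$, and set to zero every generator that carries an index greater than $n$. The result has the form $f(\pi,m)\,\theta^1\cdots\theta^n$. Replacing each $\pi_l$ by $\partial/\partial\theta^l$, we obtain
\[
f(\partial/\partial\theta,m)\,(\theta^1\cdots\theta^n)\in B_n.
\]
The second step is a $GL_n$-equivariant isomorphism onto $B_n$, because the derivatives of $\theta^1\cdots\theta^n$ form a basis of the exterior algebra on $\theta^1,\dots,\theta^n$. The composite is therefore a degree preserving map
\[
\ev\colon K^0\to C_n.
\]
On $K^0$ we consider the operator
\[
D=d_0+\frac{\partial}{\partial\pi_l}\,\iota_l.
\]
We will not need $D^2=0$.
\end{npar}

\begin{lemma}\label{fourier}
We have $\ev\circ D=d\circ\ev$. If $w\in\Sym(\cW)$ has weight $p\le n$, then $\ev(u^{n-p}w)$ is $(n-p)!$ times the value of $w$ in dimension $n$.
\end{lemma}

\begin{proof}
Setting to zero the generators with an index greater than $n$ commutes with $d_0$. It commutes with $\iota_l$ and $\partial/\partial\pi_l$ for $l\le n$, and it kills the image of $\iota_l$ for $l>n$. So we may work in dimension $n$.

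The operators $d_0$ and $\iota_l$ involve only the variables $m$, so they commute with the Fourier transform. Further, $\theta^l\cdot\theta^1\cdots\theta^n=0$, and the anticommutator of $\theta^l$ with $\partial/\partial\theta^j$ is $\delta^l_j$. Hence $\partial/\partial\pi_l$ is transformed into multiplication by $\theta^l$. This gives the first claim.

For a monomial $\theta^I$ with $|I|=p$ we have, in dimension $n$,
\[
u^{n-p}\theta^I=(n-p)!\prod_{l\notin I}(\pi_l\theta^l)\cdot\theta^I.
\]
Its transform is $(n-p)!\,\theta^I$, which gives the second claim.
\end{proof}

\begin{npar}\textbf{Relations.}
Adjoin also even variables $\rho_l$ of degree $-2$ and weight $-1$, transforming like the $\pi_l$. Put $\rho T=\rho_lT^l$ for $T\in\cT$, and let
\[
K=\Sym(\kk u\oplus\pi\cT\oplus\cW\oplus\rho\cT)_n=K^0\oplus K^1\oplus K^2\oplus\cdots,
\]
where the superscript is the number of factors $\rho$. The component $\rho_l\theta^l$ is not allowed. All the generators have positive weight, so $K$ is finite-dimensional.

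The operator
\[
\delta=\frac{\partial}{\partial\theta^l}\frac{\partial}{\partial\rho_l}
\]
satisfies $\delta^2=0$. It removes the root $\rho$ of a component $\rho T$ and joins the output of $T$ to a leaf of the graph. This never creates a component $\rho_l\theta^l$, so $\delta$ maps $K^j$ to $K^{j-1}$.
\end{npar}

\begin{lemma}\label{pres}
The sequence $K^1\xrightarrow{\ \delta\ }K^0\xrightarrow{\ \ev\ }C_n\to0$ is exact.
\end{lemma}

\begin{proof}
Fix the number of factors $\pi$ and the number of factors $m_J$ of each length $|J|$. Let $q$ be the total number of factors $m$. These factors carry $q$ upper indices, and invariants exist only if they and the $\pi$ carry $n+q$ lower indices in all.

Let $V$ be the span of the $\theta^i$. The homogeneous component under consideration, in the variables $\pi$ and $m$, is the space of coinvariants of $V^{\otimes q}\otimes(V^*)^{\otimes(n+q)}$ under a finite group acting by signed permutations. This description holds compatibly in dimensions $N$ and $n$. Taking coinvariants is exact, so we may work with the tensor space itself. Then $K^0$ and $C_n$ are replaced by
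\[
\Hom_{GL(V)}\bigl(V^{\otimes(n+q)},\ \Lambda^nV\otimes V^{\otimes q}\bigr)
\]
for $\dim V=N$ and $\dim V=n$ respectively, and $\ev$ becomes restriction.

Let $\epsilon\in\kk[S_{n+q}]$ be the antisymmetrizing idempotent of the set $\{1,\dots,n\}$. For $j>n$, let $\epsilon_j$ be that of the set $\{1,\dots,n,j\}$. By \ref{graphs}, the first $\Hom$ space is $\epsilon\,\kk[S_{n+q}]$. Restriction is surjective with kernel $\epsilon\mathcal J$, where $\mathcal J$ is the sum of the blocks with more than $n$ rows.

In a graph of $K^1$, some upper index $j$ is contracted with $\rho$, and $n+1$ lower indices are contracted with $\theta$. The operator $\delta$ produces the alternating sum of the contractions of $j$ with each of these $n+1$ indices. The image of $\delta$ is therefore $\sum_j\epsilon_j\kk[S_{n+q}]$, and this lies in $\epsilon\mathcal J$. It remains to show that
\[
\sum_{j>n}\epsilon_jS^\lambda=\epsilon S^\lambda
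\]
for every irreducible module $S^\lambda$ whose diagram has more than $n$ rows. We use a content computation of the kind made for chessboard complexes in \cite{FH}.

We may work over $\mathbb Q$ with an invariant positive definite form, so that the $\epsilon_j$ are orthogonal projections. Suppose that $v\in\epsilon S^\lambda$ is orthogonal to the left hand side. Then $\epsilon_jv=0$ for all $j>n$. Since $(n+1)\epsilon_j=\bigl(1-\sum_{i\le n}(i\,j)\bigr)\epsilon$, summing over $j$ gives
\[
Qv=qv,\qquad\text{where}\quad Q=\sum_{i\le n<j}(i\,j).
\]
The element $Q$ is the sum of the transpositions of $S_{n+q}$, minus the corresponding sums for $S_n$ and $S_q$. Each such sum acts on an irreducible module by the sum of the contents of its diagram.

By the Pieri rule, $\epsilon S^\lambda$ is the direct sum of the $S_q$-modules $S^\mu$ for which $\lambda/\mu$ consists of $n$ boxes in distinct rows $r_1<\dots<r_n$. On such a summand, $Q$ acts by the scalar
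\[
\sum_{s=1}^n(\mu_{r_s}+1-r_s)+\binom n2=\sum_{s=1}^n\mu_{r_s}-\sum_{s=1}^n(r_s-s).
\]
This is at most $|\mu|=q$. Equality forces $r_s=s$ for all $s$, and it forces $\mu$ to have at most $n$ rows. Then $\lambda$ would have exactly $n$ rows, contrary to our assumption. Hence $v=0$.
\end{proof}

Let $\Phi_sK$ be the span of the graphs with at most $s$ connected components, and put $\Phi_sC_n=\ev(\Phi_sK^0)$. The following is the precise form of Theorem \ref{thmB}.

\begin{theorem}\label{gr}
The filtration $\Phi$ on $C_n$ is finite and is preserved by $d$. The map $\ev$ induces an isomorphism of complexes
\[
\bigl(\Sym(\cG)_n,\,d'\bigr)\ \simeq\ \gr^\Phi C_n,
\]
under which $\Sym^s(\cG)_n$ corresponds to $\gr^\Phi_sC_n$.
\end{theorem}

\begin{proof}
Write $\delta=\delta'+\delta''$, where $\delta'$ collects the terms in which both derivatives act on the same component. Then $\delta'$ is the derivation that sends $\rho T$ to $\Div T$ and kills the other generators. The operator $\delta''$ merges two components, so it lowers the filtration.

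By Lemma \ref{inj}, the complex of generators under $\delta'$ has cohomology $\cG$, lying in the part without $\rho$. In characteristic $0$ the functor $\Sym$ commutes with cohomology. Hence $(K,\delta')$ is exact at $K^1$, separately for each number of components, and
\[
K^0/\delta'K^1=\Sym(\cG)_n.
\]

We claim that the leading term of every nonzero element of $\delta K^1$ lies in $\delta'K^1$. Write the element as $\delta\alpha$ with $\alpha\in\Phi_sK^1$ and $s$ minimal. Let $\alpha_s$ be the part of $\alpha$ with exactly $s$ components. If $\delta'\alpha_s=0$, then $\alpha_s=\delta'\gamma$ for some $\gamma\in K^2$ with $s$ components. In that case $\alpha-\delta\gamma$ lies in $\Phi_{s-1}K^1$ and has the same image under $\delta$, contradicting minimality. So $\delta'\alpha_s\ne0$, and it is the leading term.

Conversely, every nonzero homogeneous element $\delta'\alpha_s$ is the leading term of $\delta\alpha_s$. By Lemma \ref{pres} we obtain
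\[
\gr^\Phi C_n=K^0/\delta'K^1=\Sym(\cG)_n.
\]

Finally, decompose $D$ in the same way. The terms in which $\partial/\partial\pi_l$ and $\iota_l$ act on different components lower the filtration. The remaining terms form a derivation. It kills $u$, acts as $d_0$ on wheels, and sends $\pi T$ to $-\pi(d_0T)+\kappa T$. By Lemma \ref{fourier}, $d$ therefore preserves $\Phi$ and induces $d'$ on the associated graded space.
\end{proof}

\section{Cohomology of $\cD_n$}\label{sec4}

\begin{theorem}\label{qis}
The maps $\varphi$ and $\widehat\varphi$ of \ref{basic} are quasi-isomorphisms.
\end{theorem}

\begin{proof}
Let $w\in R_n$ be a monomial of weight $p$ with $s$ factors, and call $s+n-p$ its level. The differential of $R_n$ keeps the number of factors and raises the weight by one, so it lowers the level. We filter $R_n$ by level. The associated graded complex then has zero differential.

By Lemma \ref{fourier},
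\[
\varphi(w)=\frac{\ev(u^{n-p}w)}{(n-p)!}\ \in\ \Phi_{s+n-p}\,C_n,
\]
so $\varphi$ is a filtered map. Let $\mathcal H\subset\cG$ be the span of $u$ and all the $c_k$, $b_{a,k}$ and $e_{a,k}$. The rule $w\mapsto u^{n-p}w/(n-p)!$ identifies $\gr R_n$ with $\Sym(\mathcal H)_n$. By Theorem \ref{gr}, the map $\gr\varphi$ then becomes the inclusion
\[
\Sym(\mathcal H)_n\to\Sym(\cG)_n.
\]
This is a quasi-isomorphism by Proposition \ref{HG}. Both filtrations are finite, so $\varphi$ is a quasi-isomorphism.

Now filter the source of $\widehat\varphi$ by the degree in $R_n$. Give the target the Hochschild--Serre filtration for the subalgebra $\gl_n$. Since $B_n$ is a direct sum of finite-dimensional rational $GL_n$-modules, the first page of the target is $H^\bullet(\gl_n,\kk)\otimes C_n$. The map induced by $\widehat\varphi$ on the first pages is the tensor product of $\varphi$ with the isomorphism $\Lambda(h_1,\dots,h_n)\simeq H^\bullet(\gl_n,\kk)$. Hence $\widehat\varphi$ is an isomorphism on the second pages, and so on cohomology.
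\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Theorem \ref{qis}, we must compute the cohomology of the complex $(U\otimes\Theta)/(\text{weight}>n)$.

The algebra $\Theta$ is the de Rham complex of a polynomial ring. By the Poincar\'e lemma,
\[
\Theta=\kk\oplus\Pi\oplus d\Pi,
\]
where $\Pi\simeq\Theta_+/d\Theta$ is a subspace, homogeneous for degree and weight, on which $d$ is injective. Choose a homogeneous basis of $\Pi$. Our complex is the direct sum of $U^{(n)}$ and of the complexes
\[
\beta\,U^{(n-p)}\ \oplus\ (d\beta)\,U^{(n-p-1)},
\]
where $\beta$ runs over the basis elements of weight $p\le n$. Here $U^{(-1)}=0$.

Up to a shift, such a complex is the cone of the surjection $U^{(n-p)}\to U^{(n-p-1)}$. The kernel of this surjection is the weight $n-p$ part of $U$, with zero differential. The cohomology of the cone is therefore $\beta$ times this kernel. Summing over $\beta$, we obtain
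\[
H^\bullet(\cD_n,\kk)\simeq H^\bullet(U^{(n)})\oplus\bigl(\Lambda(h_1,\dots,h_n)\otimes P_n\bigr).
\]

The forms $\omega$ and $\Omega$ on $\cD_n$ are pulled back from the corresponding forms on $W_n$. By Theorem \ref{known}(a), the first summand is thus an embedded copy of $H^\bullet(W_n,\kk)$. Every class of positive degree is represented by a cocycle whose terms have weight greater than $n/2$, so all products of such classes vanish.

Finally, $d$ raises both the weight and the degree of $\Theta$ by one. The Poincar\'e series of $\Theta_+$ is therefore $1+zt$ times that of $\Pi$. There are $p-1$ variables $b_{a,k}$ of weight $p$, and the formula for $P_n(t)$ in the introduction follows.
\end{proof}

Let $(p_1,p_2,\dots)=(2,3,3,4,4,4,\dots)$ be the weights of the variables $b_{a,k}$ in increasing order. For $n\ge2$, let $r(n)$ be the largest $r\ge0$ such that $p_1+\dots+p_{r+1}+r\le n$.

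\begin{corollary}\label{cor}\leavevmode
\begin{enumerate}[label=\alph*)]
\item For $n\ge2$, the least positive degree in which $H^\bullet(\cD_n,\kk)$ is nonzero is $2n-r(n)$. As $n\to\infty$, we have $r(n)\sim\frac12(3n)^{2/3}$.
\item The homology $H_\bullet(\Der\kk\langle x_1,\dots,x_n\rangle,\kk)$ is finite-dimensional, and it is dual to the space described in Theorem \ref{thmA}.
\end{enumerate}
\end{corollary}

\begin{proof}
A monomial of $R_n$ of weight $n$ with exactly $r$ factors $e$ has degree $2n-r$. The differential identifies the $r$-forms in $\Pi$ with the closed $(r+1)$-forms in $\Theta$. The least weight of a nonzero closed $(r+1)$-form is that of the product of the $r+1$ lightest variables $e$, namely $\sum_{j\le r+1}(p_j+1)$. So the least weight of a nonzero $r$-form in $\Pi$ is $p_1+\dots+p_{r+1}+r$.

Multiplying by powers of $c_1$, we see that $P_n$ is nonzero in degree $2n-r$ exactly when $0\le r\le r(n)$. Since $H^j(W_n,\kk)=0$ for $0<j\le2n$, this proves the first assertion of (a). The variables of weight at most $p$ number $\binom p2$, and their total weight is asymptotic to $p^3/3$. This gives the asymptotic formula.

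For (b), recall that the Euler derivation $x_i\mapsto x_i$ grades both the chain complex and the cochain complex, and that it acts trivially on homology. So only the components of Euler degree zero contribute. The negative part of the Lie algebra is the $n$-dimensional space of constant derivations, so these components are finite-dimensional. They are dual to each other.
\end{proof}

\begin{npar}\textbf{Example.}
The Poincar\'e polynomial of $H^\bullet(W_2,\kk)$ is $1+2t^5+t^7+2t^8$. The space $P_2$ is spanned by the $4$-cocycle $b_{1,1}=\tr(X\Omega)$. The new classes for $n=2$ are therefore $b_{1,1}$, $h_1b_{1,1}$, $h_2b_{1,1}$ and $h_1h_2b_{1,1}$, and the Poincar\'e polynomial of $H^\bullet(\cD_2,\kk)$ is
\[
1+t^4+3t^5+2t^7+3t^8.
\]
\end{npar}

\end{document}
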